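\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hdot}{\dot{H}^1}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\title[Threshold solutions for the critical wave equation]{A short proof of the classification of threshold solutions for the energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

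\begin{document}

\begin{abstract}
Duyckaerts and Merle classified the solutions of the focusing energy-critical wave equation, in dimensions $3$, $4$ and $5$, that have the energy of the ground state $W$. We give a direct proof of their result, starting from the local Cauchy theory and the sharp Sobolev inequality with remainder. It uses no profile decomposition and no modulation equations. The Kenig--Merle theorem is not used either, and its scattering part is recovered. The main point is that in self-similar variables the equation is a damped wave equation on a hemisphere, where the sharp Sobolev inequality forces the potential energy to decay. No $L^2$ assumption is needed in the blow-up case.
\end{abstract}

\maketitle

\section{Introduction and main results}
Let $N\in\{3,4,5\}$. This article deals with real solutions of
\begin{equation}
\label{CP}
\left\{
\begin{gathered}
\partial_t^2u-\Delta u=f(u):=|u|^{p-1}u,\qquad p=\tfrac{N+2}{N-2},\quad x\in\RR^N,\\
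\vec u(0)=(u_0,u_1)\in\HH:=\hdot(\RR^N)\times L^2(\RR^N),
\end{gathered}\right.
\end{equation}
where $\vec u=(u,\partial_tu)$. Each initial condition yields a maximal solution on an interval $I=(-T_-(u),T_+(u))$. The momentum $\int\partial_tu\nabla u$ and the energy
$$E(\vec u)=\frac12\|\partial_tu\|_2^2+\frac12\|\nabla u\|_2^2-\frac1{2^*}\|u\|_{2^*}^{2^*},\qquad 2^*=\frac{2N}{N-2},$$
do not depend on time. We say that two solutions $u$, $v$ agree \emph{up to symmetries} if
$$u(t,x)=\pm\lambda^{-\frac{N-2}2}v\Big(\frac{t_0\pm t}{\lambda},\frac{x-x_0}{\lambda}\Big)$$
for some $\lambda>0$, $t_0\in\RR$, $x_0\in\RR^N$ and some choice of the two signs.

The equation has the stationary solutions $\pm W_{\lambda,x_0}$, where
$$W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-\frac{N-2}2},\qquad W_{\lambda,x_0}(x)=\lambda^{-\frac{N-2}2}W\Big(\frac{x-x_0}{\lambda}\Big).$$
Their multiples are the extremals of the Sobolev inequality $\|v\|_{2^*}\le C_N\|\nabla v\|_2$ (Aubin \cite{Au76}, Talenti \cite{Ta76}). Bianchi and Egnell \cite{BE91} proved the stronger statement that, for some $c>0$ and all $v\in\hdot$,
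\begin{equation}
\label{BE}
C_N^2\|\nabla v\|_2^2-\|v\|_{2^*}^2\ge c\inf_{a\in\RR,\,\lambda>0,\,x_0\in\RR^N}\|\nabla(v-aW_{\lambda,x_0})\|_2^2 .
\end{equation}

Write $S(J)=L^{\frac{2(N+1)}{N-2}}(J\times\RR^N)$. Kenig and Merle \cite{KM08} showed that a solution with energy less than $E(W,0)$ is global and belongs to $S(\RR)$ if $\|\nabla u_0\|_2<\|\nabla W\|_2$, and has a bounded interval of existence if $\|\nabla u_0\|_2>\|\nabla W\|_2$. The \emph{threshold solutions}, those with energy equal to $E(W,0)$, were described by Duyckaerts and Merle \cite{DM08}. Our purpose is to give a simpler proof of their two theorems.

\begin{theo}[Special solutions]
\label{th.exist}
There are two radial threshold solutions $W^-$ and $W^+$ such that
\begin{gather*}
T_+(W^\pm)=+\infty,\qquad \lim_{t\to+\infty}\vec W^\pm(t)=(W,0)\text{ in }\HH,\\
\|\nabla W^-\|_2<\|\nabla W\|_2,\qquad T_-(W^-)=+\infty,\qquad \|W^-\|_{S(-\infty,0)}<\infty,\\
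\|\nabla W^+\|_2>\|\nabla W\|_2,\qquad T_-(W^+)<+\infty .
\end{gather*}
\end{theo}

\begin{theo}[Classification at the threshold]
\label{th.classif}
Let $u$ be a threshold solution, with maximal interval $I$.
\begin{enumerate}
\item\label{c.sub} If $\|\nabla u_0\|_2<\|\nabla W\|_2$, then $I=\RR$, and either $\|u\|_{S(\RR)}<\infty$ or $u=W^-$ up to symmetries.
\item\label{c.crit} If $\|\nabla u_0\|_2=\|\nabla W\|_2$, then $u=W$ up to symmetries.
\item\label{c.super} If $\|\nabla u_0\|_2>\|\nabla W\|_2$, then either $I$ is bounded or $u=W^+$ up to symmetries.
\end{enumerate}
\end{theo}

\begin{remark}
In \cite{DM08}, case \eqref{c.super} carries the extra hypothesis $u_0\in L^2$. It was removed for radial solutions in \cite{DKM12b}, and for $N=3,5$ without symmetry in \cite[Corollary 2]{KNS13b}. The proof below does not need it in any of the three dimensions.
\end{remark}

The argument of \cite{DM08} begins by combining the theorem of \cite{KM08} with the profile decomposition of \cite{BG99} to obtain a compact trajectory. Two long parts of \cite{KM08} must then be adapted to the threshold: the vanishing of the momentum and the exclusion of self-similar blow-up. Next come a modulation analysis, approximate solutions of all orders with estimates on fractional derivatives, and separate arguments for case \eqref{c.super} and for the blow-up of $W^+$. Krieger, Nakanishi and Schlag \cite{KNS13a,KNS13b} later organized the dynamics near this energy level around a one-pass theorem. They also use modulation equations and, in the scattering region, the description of type II blow-up from \cite{DKM11,DKM12a}.

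We keep the division of \cite{KNS13a} between solutions that come back close to the ground states and solutions that stay away from them. The only results taken from the literature are the local Cauchy theory, inequality \eqref{BE}, and textbook facts on the lowest eigenvalue of a Schr\"odinger operator. The simplification has two main sources.

The first concerns scattering. In self-similar variables, \eqref{CP} becomes a damped wave equation on a hemisphere, whose elliptic part is the conformal Laplacian. The Sobolev constant there is again $C_N$. The damping first brings the self-similar energy below $E(W,0)$. The solution is then trapped, and this energy decays exponentially. This one computation gives both global existence and scattering. The self-similar energy goes back to Antonini, Merle and Zaag \cite{AM01,MZ03}. For \eqref{CP} it was used, with a shifted vertex as here, in \cite[Section 6]{KM08} and \cite{DKM16} to study compact solutions, and in \cite{DJKM17} to get a Morawetz estimate. To our knowledge, combining it with the sharp Sobolev inequality to replace concentration-compactness is new. The passage from decay of the potential energy to space-time bounds is the one used in the defocusing case \cite{SS94,BS98}.

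The second concerns the neighborhood of $W$. At the threshold, \eqref{BE} shows that the distance to the ground states is controlled by the derivative of the virial functional of \cite{KM08,DM08}. The size of $\vec u-(W,0)$ is also controlled by a weighted $L^2$ norm of $u-W$, whose variation is at most $\int\|\partial_tu\|_2\,dt$. These two facts replace modulation theory, and treat the cases \eqref{c.sub} and \eqref{c.super} together.

Section \ref{sec.prelim} collects preliminaries. In Section \ref{sec.conv} we prove that a threshold solution which approaches the ground states along a sequence of times converges exponentially to one of them. The remaining threshold solutions scatter (Section \ref{sec.sub}) or blow up (Section \ref{sec.super}). Section \ref{sec.lin} identifies the exponentially converging solutions, and Section \ref{sec.proofs} concludes. Two direct computations are written out in the appendix.

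\section{Preliminaries on threshold solutions}
\label{sec.prelim}
\subsection{The Cauchy problem}
Let $\Box=\partial_t^2-\Delta$. If $2<q\le\infty$ and $\frac1q+\frac N{\tilde q}=\frac{N-2}2$, the Strichartz estimate \cite{GV95,LS95} reads, for $t_0\in J$,
\begin{equation}
\label{Stri}
\sup_{t\in J}\|\vec u(t)\|_{\HH}+\|u\|_{L^q(J,L^{\tilde q})}\le C_q\big(\|\vec u(t_0)\|_{\HH}+\|\Box u\|_{L^1(J,L^2)}\big).
\end{equation}
It covers the spaces $S(J)$ and $Z(J):=L^p(J,L^{2p})$, since $p\ge7/3$. Note that $\|f(u)\|_{L^1(J,L^2)}=\|u\|_{Z(J)}^p$. A solution is continuous in time with values in $\HH$, belongs to $Z(J)$ for compact $J$, and satisfies Duhamel's formula. By the Strichartz estimates, these are the same solutions as in \cite{KM08,DM08}. Besides existence, uniqueness and the conservation laws, we need the following standard facts (see \cite{SS94,SS98} and \cite[Section 2]{KM08}).

\begin{prop}
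\label{prop.Cauchy}
\begin{enumerate}
\item\label{criterion} If $\|u\|_{Z(0,T_+)}<\infty$, then $T_+=+\infty$ and $\|u\|_{S(0,+\infty)}<\infty$.
\item\label{small} If $\|\vec u(t_0)\|_{\HH}$ is small, then $u$ is global and $\sup_t\|\vec u(t)\|_{\HH}+\|u\|_{Z(\RR)}\le C\|\vec u(t_0)\|_{\HH}$.
\item\label{stab} Let $U$ be a solution on a compact interval $J$. There are $\eps,C>0$ such that any solutions $u,v$ whose data at some $t_0\in J$ are within $\eps$ of $\vec U(t_0)$ exist on $J$, and
$\sup_J\|\vec u-\vec v\|_{\HH}+\|u-v\|_{Z(J)}\le C\|\vec u(t_0)-\vec v(t_0)\|_{\HH}$.
\item\label{fsp} If two solutions have the same data on $\{|x-x_0|<R\}$ at time $t_0$, they coincide on $\{|x-x_0|<R-|t-t_0|\}$ as long as both exist.
\end{enumerate}
\end{prop}

Fix a smooth $\varphi:\RR^N\to[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put $\varphi_R(x)=\varphi(x/R)$ and
$$r(u)=|\partial_tu|^2+|\nabla u|^2+\frac{u^2}{|x|^2}+|u|^{2^*}.$$
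Points \eqref{small} and \eqref{fsp}, with Hardy's inequality, give at once:

\begin{claim}[Exterior estimate]
\label{cl.ext}
If $\nu:=\|(1-\varphi_{R/2})\vec u(t_0)\|_{\HH}$ is small, then $u$ coincides on $\{|x|>R+|t-t_0|\}$ with a global solution whose norms in $L^\infty(\RR,\HH)$ and $Z(\RR)$ are at most $C\nu$. In particular $\int_{|x|>R+|t-t_0|}r(u)\,dx\le C\nu^2$. For fixed $u$ and $t_0$, $\nu\to0$ as $R\to\infty$.
\end{claim}

\subsection{Variational and virial estimates}
Let
$$A:=\|\nabla W\|_2^2=\|W\|_{2^*}^{2^*}=NE(W,0),\qquad K(v):=\|\nabla v\|_2^2-\|v\|_{2^*}^{2^*}.$$
If $\|\nabla v\|_2^2=\zeta A$, the sharp Sobolev inequality takes the form $\|v\|_{2^*}^{2^*}\le A\zeta^{\frac N{N-2}}$. Hence
\begin{equation}
\label{defj}
E(v,0)\ge j(\zeta):=A\Big(\frac\zeta2-\frac{1}{2^*}\zeta^{\frac N{N-2}}\Big),\qquad j(1)=E(W,0),\quad j'(1)=0.
\end{equation}
Since $\frac2{N-2}\ge\frac12$, it also gives
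\begin{equation}
\label{Kpos}
\zeta\le1\ \Longrightarrow\ K(v)\ge\tfrac12(1-\zeta)\|\nabla v\|_2^2\quad\text{and}\quad E(v,0)\ge\tfrac1N\|v\|_{2^*}^{2^*}.
\end{equation}

Let $\MM=\{(\pm W_{\lambda,x_0},0)\}$ be the set of ground states, and $\vec W=(W,0)$. For a threshold solution $u$, define
$$D(t):=\|\vec u(t)\|_{\HH}^2-A,\qquad \dd(t):=|D(t)| .$$
These quantities are preserved by the symmetries. The equality $NE(\vec u)=A$ can be written
\begin{equation}
\label{DK}
D=-\frac{N-2}{2}\big(\|\partial_tu\|_2^2+K(u)\big).
\end{equation}

\begin{claim}
\label{cl.var}
Let $u$ be a threshold solution. Either $\vec u$ is constant and belongs to $\MM$, or $D(t)$ and $\|\nabla u(t)\|_2^2-A$ never vanish and have the same sign, independent of $t$. Moreover, there is a constant $C_0=C_0(N)$ such that
\begin{equation}
\label{dist}
\forall t,\quad\exists\vec W_*\in\MM,\qquad\|\vec u(t)-\vec W_*\|_{\HH}\le C_0\dd(t).
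\end{equation}
In particular $\|\partial_tu(t)\|_2\le C_0\dd(t)$.
\end{claim}
\begin{proof}
Let $m=\|\nabla u\|_2^2-A$, so that $D=m+\|\partial_tu\|_2^2$. If $m\geq0$, then $D\ge m$. If $m\le0$, then $K(u)\ge0$, so \eqref{DK} gives $\frac N2\|\partial_tu\|_2^2\le|m|$ and $D\le m/3$. Thus $D$ and $m$ have the same sign and $|m|\le3\dd$.

Estimate \eqref{dist} is obvious if $\dd$ is bounded below, because $\|\vec u\|^2_{\HH}\le A+\dd$. Assume that $\dd$ is small, and let $\zeta=1+m/A$. By \eqref{defj},
$$\frac12\|\partial_tu\|_2^2+\frac1{2^*}\Big(A\zeta^{\frac N{N-2}}-\|u\|_{2^*}^{2^*}\Big)=j(1)-j(\zeta)\le C\dd^2,$$
and both terms on the left are nonnegative. So $\|\partial_tu\|_2\le C\dd$, and the left-hand side of \eqref{BE} for $v=u$ is at most $C\dd^2$. This gives $\|\nabla(u-aW_{\lambda,x_0})\|_2\le C\dd$ for some $a,\lambda,x_0$ (if $\dd=0$, by the description of the extremals). Comparing norms, $\big||a|-1\big|\le C\dd$, and \eqref{dist} follows. Finally, if $D$ vanishes at some time, then $u$ is stationary by \eqref{dist} and uniqueness.
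\end{proof}

We use the same localized virial quantities as \cite{DM08}:
$$g_\rho(t)=\int\varphi_\rho\,\partial_tu\Big(x\cdot\nabla u+\frac{N-1}2u\Big)dx,\qquad y_\rho(t)=\int\varphi_\rho u^2dx .$$
For a threshold solution (see Appendix \ref{app}),
\begin{align}
\label{g'}
g_\rho'&=\frac{D}{N-2}+O\Big(\int_{|x|\ge\rho}r(u)\,dx\Big),\\
\label{y''}
y_\rho''&=4\|\partial_tu\|_2^2+\frac{4D}{N-2}+O\Big(\int_{|x|\ge\rho}r(u)\,dx\Big).
\end{align}

\section{Convergence to a ground state}
\label{sec.conv}
In this section $D$ may have either sign.

\begin{prop}
\label{prop.conv}
Let $u$ be a nonstationary threshold solution such that $\liminf_{t\to T_+}\dd(t)=0$. Then $T_+=+\infty$, and there are $\vec W_*\in\MM$ and $c,C>0$ such that
\begin{equation}
\label{expo}
\forall t\ge0,\qquad\|\vec u(t)-\vec W_*\|_{\HH}\le Ce^{-ct}.
\end{equation}
Moreover $\liminf_{t\to-T_-}\dd(t)>0$.
\end{prop}

The proof rests on two lemmas. Estimate \eqref{loc1} is a local form of the virial estimate of \cite[Section 3]{DM08}. Lemma \ref{lem.return} is a version at the threshold of the one-pass theorem of \cite{NS11,KNS13a,KNS13b}. As in \cite{KNS13a}, it is proved by a virial identity and finite speed of propagation.

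\begin{lemma}[Estimates near $W$]
\label{lem.local}
For every small $\eps_1>0$ there are $\delta_1,C>0$ with the following properties. Let $u$ be a threshold solution and $h=u-W$.
\begin{enumerate}
\item If $\|\vec h\|_{\HH}\le\eps_1$ on $[t_1,t_2]$, then for all $t,t'\in[t_1,t_2]$,
\begin{gather}
\label{loc1}
\int_{t_1}^{t_2}\dd\le C\big(\dd(t_1)+\dd(t_2)\big),\\
\label{loc2}
\|\vec h(t)\|_{\HH}\le C\Big(\|\vec h(t')\|_{\HH}+\int_{t_1}^{t_2}\dd\Big).
\end{gather}
\item\label{trap} If $\dd\le\delta_1$ on an interval $J$, and $\|\vec h(t_0)\|_{\HH}\le C_0\delta_1$ for one $t_0\in J$, then $\|\vec h\|_{\HH}\le\eps_1/3$ on $J$.
\end{enumerate}
\end{lemma}

We fix such a small $\eps_1$ and the corresponding $\delta_1$.

\begin{lemma}[No return]
\label{lem.return}
There is $\delta\in(0,\delta_1)$ such that, for every threshold solution with zero momentum and all $t_1<t_2$,
$$\dd(t_1)\le\delta\ \text{ and }\ \dd(t_2)\le\delta\quad\Longrightarrow\quad\dd<\delta_1\text{ on }[t_1,t_2].$$
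\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop.conv}]
Choose $t_n\to T_+$ with $\dd(t_n)\to0$. Then $\|\partial_tu(t_n)\|_2\to0$ and $\|\nabla u(t_n)\|_2$ is bounded, so the momentum is zero. Fix $t_0$ with $\dd(t_0)\le\delta$. By Lemma \ref{lem.return}, $\dd<\delta_1$ on $[t_0,T_+)$. By \eqref{dist} and the symmetries, we may assume $\|\vec u(t_0)-\vec W\|_{\HH}\le C_0\delta_1$. Lemma \ref{lem.local} \eqref{trap} then gives $\|\vec u-\vec W\|_{\HH}\le\eps_1/3$ on $[t_0,T_+)$. Hence $T_+=+\infty$, by Proposition \ref{prop.Cauchy} \eqref{stab} with $U=W$.

Applying \eqref{loc1} on $[t,t_n]$ and letting $n\to\infty$, we get $\int_t^\infty\dd\le C\dd(t)$ for $t\ge t_0$. This differential inequality yields $\int_t^\infty\dd\le Ce^{-ct}$. The elements of $\MM$ within $\eps_1$ of $\vec W$ form a compact set, since $W_{\lambda,x_0}\rightharpoonup0$ as $|\log\lambda|+|x_0|\to\infty$. By \eqref{dist}, a subsequence of $\vec u(t_n)$ thus converges to some $\vec W_*\in\MM$, and $\|\vec u-\vec W_*\|_{\HH}\le\eps_1$ on $[t_0,+\infty)$. Using the symmetries again, assume $\vec W_*=\vec W$. Then \eqref{loc2} on $[t,t_n]$, with $t'=t_n$ and $n\to\infty$, gives \eqref{expo}.

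If also $\dd(t_n')\to0$ for some $t_n'\to-T_-$, the two lemmas give $\dd<\delta_1$ and $\|\vec u-\vec W\|_{\HH}\le\eps_1$ on the whole of $I$. By \eqref{loc1} on $[t_n',t_n]$, $\dd$ vanishes identically, and $u$ is stationary, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.local}]
\emph{Proof of \eqref{loc1}.} Take $\phi\in C_0^\infty(\RR^N)$ with $\|\nabla(\phi-W)\|_2\le\eps_1$, and let $G(t)=\int\phi\,\partial_tu$. Then $|G|\le C_0\|\phi\|_2\,\dd$, and
$$G'=\langle\Delta u+f(u),\phi\rangle=-K(u)+\langle\Delta u+f(u),\phi-u\rangle .$$
The map $v\mapsto\Delta v+f(v)$ is Lipschitz on bounded sets from $\hdot$ to $\dot H^{-1}$, and it vanishes at the ground states. By \eqref{dist}, the last term is $O(\eps_1\dd)$. Also $\|\partial_tu\|_2^2\le C_0\eps_1\dd$. So \eqref{DK} gives
$$G'=\frac{2D}{N-2}+O(\eps_1\dd),$$
with a constant depending only on $N$. As $D$ does not change sign, \eqref{loc1} follows by integration if $\eps_1$ is small.

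\step{Proof of \eqref{loc2}.} Let $n(t)=\|W^{\frac{p-1}2}h(t)\|_2$, so that $n\le C\|\nabla h\|_2$. Expanding the energy at $\vec W$,
$$0=E(\vec u)-E(\vec W)=\tfrac12\|\vec h\|_{\HH}^2-\tfrac p2n^2+O(\|\vec h\|_{\HH}^3).$$
Hence $\|\vec h\|_{\HH}\le Cn$. It remains to note that $W\le1$, so that
$$|n(t)-n(t')|\le\int_{t_1}^{t_2}\|\partial_tu\|_2\le C_0\int_{t_1}^{t_2}\dd .$$

\step{Proof of \eqref{trap}.} On a compact subinterval of $J$ containing $t_0$ where $\|\vec h\|_{\HH}\le\eps_1$, estimates \eqref{loc1} and \eqref{loc2} give $\|\vec h\|_{\HH}\le C\delta_1$. This is at most $\eps_1/3$ if $\delta_1$ is small, and we conclude by continuity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.return}]
Let $\delta$ be small and suppose that $\dd$ reaches $\delta_1$ on $[t_1,t_2]$. All constants below are independent of $\delta$ and $u$. Shrinking the interval, we may assume that $\dd(t_1)=\dd(t_2)=\delta$ and $\dd\ge\delta$ on $[t_1,t_2]$. With $T=t_2-t_1$, this implies
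\begin{equation}
\label{deltaT}
\delta T\le\int_{t_1}^{t_2}\dd .
\end{equation}
By \eqref{dist}, $\vec u(t_i)$ is within $C_0\delta$ of some $(\pm W_{\lambda_i,x_i},0)$, $i=1,2$. Reversing time if necessary, and using the other symmetries, we may assume that the first one is $\vec W$ and that $\lambda_2\le\lambda_1=1$.

\step{Step 1. Lower bound.} Let $t_*$ be the first time after $t_1$ when $\dd=\delta_1$. By Lemma \ref{lem.local} \eqref{trap}, estimate \eqref{loc2} holds on $[t_1,t_*]$. Therefore
\begin{equation}
\label{lower}
\delta_1=\dd(t_*)\le C\|\vec u(t_*)-\vec W\|_{\HH}\le C\Big(\delta+\int_{t_1}^{t_2}\dd\Big).
\end{equation}

\step{Step 2. Bound on $g_\rho'$.} Let $R=\delta^{-3/2}$ and $\rho=R+T$. By the decay of $W$, we have $\|(1-\varphi_{R/2})\vec u(t_1)\|_{\HH}\le C(\delta+R^{-1/2})\le C\delta^{3/4}$. Claim \ref{cl.ext} gives
\begin{equation}
\label{ext}
\forall t\in[t_1,t_2],\qquad\int_{|x|\ge\rho}r(u)\,dx\le C\delta^{3/2}\le C\delta^{1/2}\dd(t).
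\end{equation}
The error term in \eqref{g'} is thus absorbed, and
\begin{equation}
\label{upper}
\int_{t_1}^{t_2}\dd\le C\big(|g_\rho(t_1)|+|g_\rho(t_2)|\big).
\end{equation}

\step{Step 3. Bound on $g_\rho(t_i)$.} Since $\lambda_i\le1$, the norm of $\nabla u(t_i)$ in $L^2(|x-x_i|\le1)$ is bounded below by a constant. By \eqref{ext}, $|x_i|\le\rho+1\le2\rho$. In the definition of $g_\rho(t_i)$, write $x=x_i+(x-x_i)$. The momentum is zero and $\|\partial_tu(t_i)\|_2\le C_0\delta$, so \eqref{ext} bounds the contribution of $x_i$:
$$\Big|x_i\cdot\int\varphi_\rho\,\partial_tu\nabla u\Big|=\Big|x_i\cdot\int(1-\varphi_\rho)\,\partial_tu\nabla u\Big|\le C\rho\,\delta^{7/4}.$$
For the other terms, note that $N-2\ge\frac{N-1}2$, so that
$$|W_{\lambda_i,x_i}|+|x-x_i|\,|\nabla W_{\lambda_i,x_i}|\le C\lambda_i^{1/2}|x-x_i|^{-\frac{N-1}2}.$$
This function has norm at most $C\rho^{1/2}$ in $L^2(|x-x_i|\le4\rho)$. The same expression for $u(t_i)\mp W_{\lambda_i,x_i}$ has norm at most $C\rho\delta$, by the H\"older and Sobolev inequalities. By Cauchy--Schwarz, these terms contribute at most $C\delta(\rho^{1/2}+\rho\delta)$. Since $\rho^{1/2}\le\rho R^{-1/2}=\rho\delta^{3/4}$, we obtain with \eqref{deltaT}
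$$|g_\rho(t_i)|\le C(R+T)\delta^{7/4}\le C\delta^{1/4}+C\delta^{3/4}\int_{t_1}^{t_2}\dd .$$
By \eqref{upper}, $\int_{t_1}^{t_2}\dd\le C\delta^{1/4}$. This contradicts \eqref{lower} for small $\delta$.
\end{proof}

\section{Scattering in the subcritical case}
\label{sec.sub}

\begin{prop}
\label{prop.scat}
Let $u$ be a solution of \eqref{CP} such that, for some $\delta\in(0,1/3)$,
\begin{equation}
\label{hyp.scat}
E(u_0,u_1)\le E(W,0),\qquad\sup_{0\le t<T_+}\|\nabla u(t)\|_2^2\le(1-3\delta)A .
\end{equation}
Then $T_+=+\infty$ and $\|u\|_{S(0,+\infty)}<\infty$.
\end{prop}

\begin{remark}
If $E(u_0,u_1)<E(W,0)$ and $\|\nabla u_0\|_2^2<A$, then \eqref{hyp.scat} holds by \eqref{defj} and continuity. So the proposition contains the scattering part of \cite[Theorem 1.1]{KM08}. It is also a consequence of \cite[Corollary 1.5]{DKM12a}, whose proof uses the classification of compact solutions.
\end{remark}

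The key is the first of the next two lemmas. The second is due to Duyckaerts, Kenig and Merle \cite[Section 3]{DKM11}, and we include its short proof.

\begin{lemma}[Decay in an expanding cone]
\label{lem.cone}
For all $\delta\in(0,1/3)$ and $\eps>0$ there is $\eta\in(0,1)$ with the following property. Let $v\in Z(0,1)$, with $\vec v\in C([0,1],\HH)$, satisfy
$$\Box v=f(v)+e,\qquad\|e\|_{L^1((0,1),L^2)}\le\eta,$$
and, for all $t\in[0,1]$,
$$\supp\vec v(t)\subset\{|x|\le t+\eta\},\quad E(\vec v(t))\le E(W,0)+\eta,\quad\|\nabla v(t)\|_2^2\le(1-2\delta)A .$$
Then $\|v(1)\|_{2^*}\le\eps$.
\end{lemma}

\begin{lemma}[Regular part]
\label{lem.regular}
Let $u$ be a solution with $T_+<\infty$ such that $\vec u$ is bounded in $\HH$ on $[0,T_+)$. There are a finite set $\Sigma\subset\RR^N$ and a solution $\bar u$ on a closed interval $[T_0,T_+]$, $0\le T_0<T_+$, such that $u(t,x)=\bar u(t,x)$ whenever $T_0\le t<T_+$ and $\dist(x,\Sigma)>T_+-t$.
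\end{lemma}

\subsection{Reduction to the two lemmas}
\begin{proof}[Proof of Proposition \ref{prop.scat}]
By \eqref{Kpos} and \eqref{hyp.scat}, $\vec u$ is bounded in $\HH$ on $[0,T_+)$. If $T_+<\infty$, let $\bar u$ and $\Sigma$ be as in Lemma \ref{lem.regular}. If $T_+=+\infty$, let $\bar u=0$. We first show
\begin{equation}
\label{L2*}
\lim_{t\to T_+}\|u(t)-\bar u(t)\|_{2^*}=0 .
\end{equation}

\step{Step 1. Truncation.} Fix $\eps>0$, let $\eta$ be given by Lemma \ref{lem.cone}, and put
$$\Omega=\{(t,x):\ 0\le t\le1,\ t+\eta/2<|x|<t+\eta\}.$$
Let $(u_n)$ be a sequence of solutions on $[0,1]$ that satisfy the two bounds in \eqref{hyp.scat} on this interval, and such that
\begin{equation}
\label{shell}
\sup_{0\le t\le1}\int\mathbf 1_\Omega\big(|\nabla_{t,x}u_n|^2+|u_n|^{2^*}\big)dx+\|\mathbf 1_\Omega u_n\|_{Z(0,1)}\longrightarrow0 .
\end{equation}
We claim that
\begin{equation}
\label{trunc}
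\|u_n(1)\|_{L^{2^*}(|x|\le1+\eta/2)}\le\eps\quad\text{for large }n .
\end{equation}
Take a smooth $\chi(t,x)\in[0,1]$, equal to $1$ for $|x|\le t+\eta/2$ and to $0$ for $|x|\ge t+\eta$. Let $v_n=\chi u_n$ and $\tilde v_n=(1-\chi)u_n$. By \eqref{shell},
$$\Box v_n-f(v_n)=2\partial_t\chi\,\partial_tu_n-2\nabla\chi\cdot\nabla u_n+(\Box\chi)u_n+(\chi-\chi^p)f(u_n)$$
tends to $0$ in $L^1L^2$. Again by \eqref{shell}, uniformly in $t$,
\begin{align*}
\|\nabla u_n\|_2^2&=\|\nabla v_n\|_2^2+\|\nabla\tilde v_n\|_2^2+o(1),\\
E(\vec u_n)&=E(v_n,\partial_tv_n)+E(\tilde v_n,\partial_t\tilde v_n)+o(1).
\end{align*}
By the first line and \eqref{Kpos}, the energy of $\tilde v_n$ is nonnegative for large $n$. So $v_n$ satisfies the hypotheses of Lemma \ref{lem.cone} for large $n$, which proves \eqref{trunc}.

\step{Step 2. Proof of \eqref{L2*}.} Suppose $T_+=+\infty$. Given $\lambda_n\to+\infty$, let
$$u_n(t,x)=\lambda_n^{\frac{N-2}2}u(\lambda_nt,\lambda_nx).$$
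By Claim \ref{cl.ext} with $R=\eta\lambda_n/2$, $u_n$ coincides on $\{|x|>t+\eta/2\}$ with a solution tending to $0$ in $L^\infty(\RR,\HH)$ and $Z(\RR)$. Thus \eqref{shell} holds, and \eqref{trunc} gives $\limsup_n\|u(\lambda_n)\|_{2^*}\le\eps$. As $\eps$ and $(\lambda_n)$ are arbitrary, \eqref{L2*} follows.

Suppose $T_+<\infty$. Given $x_0\in\Sigma$ and $\lambda_n\to0^+$, we run time backward and let
$$u_n(t,x)=\lambda_n^{\frac{N-2}2}u\big(T_+-\lambda_n(t+\eta/2),\,x_0+\lambda_nx\big).$$
For large $n$, $u_n$ coincides on $\Omega$ with the same rescaling of $\bar u$. The trajectory of $\bar u$ on $[T_0,T_+]$ is compact in $\HH$, and $\bar u\in Z(T_0,T_+)$, so \eqref{shell} holds. By \eqref{trunc}, the norm of $u(t)$ in $L^{2^*}(|x-x_0|\le T_+-t)$ tends to $0$ as $t\to T_+$. This is also true for $\bar u$, and $u=\bar u$ outside these finitely many balls. Hence \eqref{L2*}.

\step{Step 3. End of the proof.} Let $q=9/4$, so that $2<q<p$, and let $\theta=q/p$. For $t_0<t<T_+$, put $X(t)=\|u\|_{Z(t_0,t)}$. By \eqref{Stri}, with $t_0$ close to $T_+$,
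$$\|u-\bar u\|_{L^q((t_0,t),L^{\tilde q})}\le C(1+X(t)^p).$$
H\"older's inequality gives $\|\cdot\|_Z\le\|\cdot\|_{L^\infty L^{2^*}}^{1-\theta}\|\cdot\|_{L^qL^{\tilde q}}^{\theta}$. With \eqref{L2*} we obtain
$$X(t)\le\|\bar u\|_{Z(t_0,T_+)}+\|u-\bar u\|_{Z(t_0,t)}\le\gamma(t_0)\big(1+X(t)^p\big),$$
where $\gamma(t_0)\to0$ as $t_0\to T_+$. If $\gamma(t_0)<1/2$, the continuous function $X$, which starts from $0$, never reaches $1$. Proposition \ref{prop.Cauchy} \eqref{criterion} concludes the proof.
\end{proof}

\subsection{The damped equation on the hemisphere}
\begin{proof}[Proof of Lemma \ref{lem.cone}]
By \eqref{Kpos}, $\|\vec v(t)\|_{\HH}\le C$. We shall choose small parameters $s_0$, $\kappa$, $\tau_0$ and $\eta$ in $(0,1/4]$, in this order. The constants $C$, $C_1$ depend only on $N$. We write $o(1)$ for a quantity that tends to $0$ with $\eta$, uniformly in $v$ and $s$, when the other parameters are fixed.

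\step{Step 1. Self-similar variables.} Let
$$\tau=t+\tau_0,\qquad s=\log\frac\tau{\tau_0},\qquad y=\frac x\tau,\qquad w(s,y)=\tau^{\frac{N-2}2}v(t,x).$$
Thus $s\in[0,s_1]$, where $s_1=\log(1+1/\tau_0)>s_0$. If $\eta\le\tau_0/2$, then on the support of $w$,
\begin{equation}
\label{supp}
|y|\le\frac{t+\eta}{t+\tau_0}\le\min\Big(1-\frac{\tau_0}4,\ s+\frac\eta{\tau_0}\Big).
\end{equation}
With $\tilde e=\tau^{\frac{N+2}2}e$ and $\omega=(1-|y|^2)^{-1/2}$, the equation becomes (see Appendix \ref{app})
\begin{equation}
\label{eq.w}
\partial_s^2w+B\partial_sw+\LL w=f(w)+\tilde e,
\end{equation}
where
$$B=-(N-1)-2y\cdot\nabla,\qquad\LL w=-\frac1\omega\Div\Big(\omega\big(\nabla w-(y\cdot\nabla w)y\big)\Big)+\frac{N(N-2)}4w .$$
In this proof, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\omega\,dy)$ on the unit ball. Since $\Div(\omega y)-(N-1)\omega=\omega^3$, an integration by parts gives, for compactly supported $z$,
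\begin{equation}
\label{damp}
\langle Bz,z\rangle=\|\omega z\|^2\ge\|z\|^2 .
\end{equation}
Let
$$Q(w)=\langle\LL w,w\rangle=\int\Big(|\nabla w|^2-(y\cdot\nabla w)^2+\frac{N(N-2)}4w^2\Big)\omega\,dy .$$
From $(1-|y|^2)(y\cdot\nabla w)^2\le|\nabla w|^2-(y\cdot\nabla w)^2$ we get
\begin{equation}
\label{Bw}
\|\omega^{-1}(B-\kappa)w\|^2\le CQ(w).
\end{equation}

In the chart $y\mapsto(y,\sqrt{1-|y|^2})$ of the upper hemisphere of $\mathbb S^N$, the inverse of the round metric is $(\delta_{ik}-y_iy_k)$ and the volume element is $\omega\,dy$. So $\LL$ is the conformal Laplacian $-\Delta_{\mathbb S^N}+\frac{N(N-2)}4$. By stereographic projection, the function
$$\tilde w(\xi)=\Big(\frac2{1+|\xi|^2}\Big)^{\frac{N-2}2}w\Big(\frac{2\xi}{1+|\xi|^2}\Big),\qquad|\xi|<1,$$
extended by $0$ to $\RR^N$, satisfies
\begin{equation}
\label{conf}
\|\nabla\tilde w\|_2^2=Q(w),\qquad\|\tilde w\|_{2^*}^{2^*}=\int|w|^{2^*}\omega\,dy\ge\|v(t)\|_{2^*}^{2^*}.
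\end{equation}

\step{Step 2. A Lyapunov functional.} As is usual for damped wave equations, we let $z=\partial_sw+\kappa w$ and consider
$$F(s)=\frac12\|z\|^2+\frac12Q(w)-\frac1{2^*}\int|w|^{2^*}\omega\,dy=\frac12\|z\|^2+E(\tilde w,0).$$
By \eqref{eq.w}, $\partial_sz+(B-\kappa)(z-\kappa w)+\LL w-f(w)=\tilde e$. Multiplying by $z\omega$ and using \eqref{damp} and \eqref{conf},
$$F'=-\|\omega z\|^2+\kappa\|z\|^2+\kappa\langle(B-\kappa)w,z\rangle-\kappa K(\tilde w)+\langle\tilde e,z\rangle .$$
This identity, in integrated form, is justified by mollifying $v$ in $x$, because $\Box v\in L^1L^2$ and the support of $w$ stays away from $|y|=1$. By \eqref{Bw} and $\kappa\le1/4$,
$$F'\le-\tfrac12\|z\|^2-\kappa K(\tilde w)+C_1\kappa^2Q(w)+\beta,\qquad\beta:=|\langle\tilde e,z\rangle| .$$
We have $\int\|\tilde e\|_{L^2(dy)}ds=\|e\|_{L^1L^2}\le\eta$. Also $z$ is bounded in $L^2(dy)$, and $\omega$ is bounded on the support of $w$ in terms of $\tau_0$. Hence $\int_0^{s_1}\beta=o(1)$.

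If $Q(w)\le(1-\sigma)A$, then $K(\tilde w)\ge\frac\sigma2Q(w)$ by \eqref{Kpos}. As $F\le\frac12\|z\|^2+\frac12Q(w)$, we have proved that for $4C_1\kappa\le\sigma\le1$,
\begin{equation}
\label{decay}
Q(w(s))\le(1-\sigma)A\quad\Longrightarrow\quad F'(s)\le-\frac{\kappa\sigma}2F(s)+\beta(s).
\end{equation}

\step{Step 3. $F$ drops below $E(W,0)$.} The norms of $\nabla w$ and of $\partial_sw-y\cdot\nabla w-\frac{N-2}2w$ in $L^2(dy)$ are equal to $\|\nabla v\|_2$ and $\|\partial_tv\|_2$. If $w(s)$ is supported in $\{|y|\le b\}$ with $b\le1/2$, then $1\le\omega\le1+b^2$ there, and $w$ and $y\cdot\nabla w$ are $O(b)$ in $L^2(dy)$. Consequently
$$Q(w(s))\le\|\nabla v(t)\|_2^2+Cb^2,\qquad F(s)\le E(\vec v(t))+Cb .$$
By \eqref{supp}, $F(0)\le E(W,0)+o(1)$. Moreover we can fix $s_0$, depending only on $\delta$ and $N$, so that $Q(w)\le(1-\delta)A$ on $[0,s_0]$ as soon as $\eta\le s_0\tau_0$. If $4C_1\kappa<\delta$, then \eqref{decay} with $\sigma=\delta$ gives
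$$F(s_0)\le F_0+o(1),\qquad F_0:=e^{-\kappa\delta s_0/2}E(W,0).$$

\step{Step 4. Trapping and decay.} From now on let $\sigma=4C_1\kappa$. As $\kappa\to0$, the difference $E(W,0)-F_0$ is of order $\kappa$, whereas $E(W,0)-j(1-\sigma)=O(\kappa^2)$ because $j'(1)=0$. We fix $\kappa$ such that $\sigma<\delta$ and $F_0<j(1-\sigma)$. Then $Q(w(s_0))<(1-\sigma)A$. As long as $Q(w)\le(1-\sigma)A$, \eqref{decay} gives
\begin{equation}
\label{decay2}
F(s)\le e^{-\kappa\sigma(s-s_0)/2}F_0+o(1).
\end{equation}
For small $\eta$ the right-hand side is less than $j(1-\sigma)$. But $F\ge j(Q(w)/A)$ by \eqref{defj}. So $Q(w)$ never reaches $(1-\sigma)A$, and \eqref{decay2} holds on $[s_0,s_1]$. By \eqref{Kpos} and \eqref{conf},
$$\frac1N\|v(1)\|_{2^*}^{2^*}\le F(s_1)\le e^{-\kappa\sigma(s_1-s_0)/2}F_0+o(1).$$
Since $s_1\to+\infty$ as $\tau_0\to0$, it remains to take $\tau_0$, and then $\eta$, small enough.
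\end{proof}

\subsection{The regular part}
\begin{proof}[Proof of Lemma \ref{lem.regular}]
Choose $t_n\to T_+$ such that the densities $(|\nabla_{t,x}u|^2+|u|^{2^*})(t_n)$ converge vaguely to a finite measure $\mu$. Let $\Sigma$ be the finite set of points with $\mu(\{x\})\ge\eps_0$, where $\eps_0$ is a small constant. If $x_0\notin\Sigma$, there is $\rho>0$ with $\mu(\{|x-x_0|\le2\rho\})<\eps_0$. Then $\varphi_\rho(\cdot-x_0)\vec u(t_n)$ is small in $\HH$ for large $n$. By Proposition \ref{prop.Cauchy} \eqref{small} and \eqref{fsp}, $u$ coincides with a global solution for $|x-x_0|<\rho/2$ and $t$ close to $T_+$. The same holds for large $|x|$, by Claim \ref{cl.ext}.

Let $\psi$ be smooth, equal to $0$ near $\Sigma$ and to $1$ where $\dist(x,\Sigma)\ge b$, for some $b>0$. By a partition of unity, $\psi\vec u(t)$ converges in $\HH$ as $t\to T_+$. As $b$ is arbitrary, $\vec u(t)$ has a weak limit. Let $\bar u$ be the solution whose data at $T_+$ are this limit, and let $[T_0,T_+]$ be an interval on which it exists.

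For $t'<T_+$, consider the solution with data $\psi\vec u(t')+(1-\psi)(\bar u,\partial_t\bar u)(t')$ at time $t'$. These data differ from those of $\bar u$ by $o(1)$ as $t'\to T_+$. By Proposition \ref{prop.Cauchy} \eqref{stab}, this solution converges to $\bar u$ on $[T_0,T_+]$. By finite speed of propagation, it equals $u$ for $T_0\le t\le t'$ and $\dist(x,\Sigma)>b+T_+-t$. Let $t'\to T_+$, then $b\to0$.
\end{proof}

\section{Blow-up in the supercritical case}
\label{sec.super}
We use the concavity argument of Levine \cite{Le74}, with a cut-off outside the light cone in the spirit of \cite{KM08,DKM13}.

\begin{prop}
\label{prop.blowup}
Let $u$ be a threshold solution such that $D\ge\delta>0$ on $[0,T_+)$. Then $T_+<\infty$.
\end{prop}
\begin{proof}
Suppose $T_+=+\infty$. Let $T$ be large and $y=y_{2T}$. By Claim \ref{cl.ext} with $R=T$, the error in \eqref{y''} tends to $0$ as $T\to\infty$, uniformly on $[0,T]$. We have $\frac4{N-2}\ge\frac43$, and $D\ge\|\partial_tu\|_2^2$ by Claim \ref{cl.var}. Hence, on $[0,T]$,
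$$y''\ge5\|\partial_tu\|_2^2+\frac\delta4,\qquad (y')^2\le4y\|\partial_tu\|_2^2\le\frac45yy''.$$
By Hardy's inequality and dominated convergence $y(0)=o(T^2)$, and so $y'(0)=o(T)$. Let $t_0=T/10$. For large $T$ we get $y'\ge\delta T/50$ on $[t_0,T]$. By convexity, $y(t_0)\le y(0)+t_0y'(t_0)$. On $[t_0,T]$ we have $(y/y')'=1-yy''/(y')^2\le-1/4$. Therefore
$$0\le\frac{y(T)}{y'(T)}\le\frac T{10}+o(T)-\frac14\cdot\frac{9T}{10},$$
which is impossible for large $T$.
\end{proof}

\section{Exponentially converging solutions}
\label{sec.lin}
If $u=W+h$, equation \eqref{CP} reads
$$\partial_t^2h+Lh=\mathcal R(h),\qquad L=-\Delta-pW^{p-1},$$
with $\mathcal R(h)=f(W+h)-f(W)-pW^{p-1}h$. We apply the Lyapunov--Perron method to the time-one map of this equation.

\subsection{The linearized flow}
The second variation of the Sobolev quotient at its minimizer $W$ shows that $\langle Lh,h\rangle\ge0$ on the hyperplane $\{h\in\hdot:\int W^ph=0\}$. On the other hand $\langle LW,W\rangle=(1-p)A<0$. The essential spectrum of $L$ on $L^2$ is $[0,+\infty)$. So $L$ has a lowest eigenvalue $-e_0^2$, $e_0>0$, with a positive, radial, exponentially decaying eigenfunction $\YY$ (see \cite[Chapter XIII]{RS78}). Furthermore,
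\begin{equation}
\label{Lpos}
h\in\hdot,\quad\int h\YY=0\quad\Longrightarrow\quad\langle Lh,h\rangle\ge0 .
\end{equation}
Otherwise the form would be negative definite on the plane spanned by $h$ and $\YY$, which meets the above hyperplane nontrivially.

Multiplication by $W^{p-1}$ is bounded from $\hdot$ to $L^2$. Thus $\partial_t^2h+Lh=0$ defines a strongly continuous group $M^t$ on $\HH$. It preserves the decomposition
$$\HH=\RR Y_-\oplus\RR Y_+\oplus\HH_0,\qquad Y_\pm=(\YY,\pm e_0\YY),$$
where $\HH_0=\{(h_0,h_1):\int h_0\YY=\int h_1\YY=0\}$, and $M^tY_\pm=e^{\pm e_0t}Y_\pm$. For a solution in $\HH_0$, the conservation of $\|\partial_th\|_2^2+\langle Lh,h\rangle$ and \eqref{Lpos} bound both terms by $C\|\vec h(0)\|_{\HH}^2$. Integrating in time, $\|W^{\frac{p-1}2}h(t)\|_2\le C(1+|t|)\|\vec h(0)\|_{\HH}$, and the same bound follows for $\|\nabla h(t)\|_2$. Denoting by $P$ the projection on $\RR Y_-$ in this decomposition, we have shown that for $t\ge0$,
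\begin{equation}
\label{linear}
M^{\pm t}P=e^{\mp e_0t}P,\qquad\|M^{-t}(1-P)\|\le C(1+t),\qquad\|M^{-t}\|\le Ce^{e_0t}.
\end{equation}

\subsection{The fixed point}
\begin{prop}
\label{prop.fixed}
For each $a\in\RR$ there is a unique solution $U^a$, defined for large $t$, such that
\begin{equation}
\label{Ua}
\|\vec U^a(t)-\vec W-ae^{-e_0t}Y_-\|_{\HH}=O(e^{-2e_0t})\quad\text{as }t\to+\infty .
\end{equation}
Every solution with $\|\vec u(t)-\vec W\|_{\HH}=O(e^{-ct})$ for some $c>0$ is one of the $U^a$.
\end{prop}
\begin{proof}
For small $z\in\HH$, let $W+h$ be the solution with $\vec h(0)=z$. By Duhamel's formula,
$$\vec h(t)=M^tz+\NN_t(z),\qquad\NN_t(z)=\int_0^tM^{t-s}\big(0,\mathcal R(h(s))\big)ds .$$
Since $p>2$, we have $|\mathcal R(h)-\mathcal R(h')|\le C(W+|h|+|h'|)^{p-2}(|h|+|h'|)|h-h'|$. Also $W\in Z(0,1)$. H\"older's inequality and Proposition \ref{prop.Cauchy} \eqref{stab} give, for $t\in[0,1]$,
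\begin{equation}
\label{quad}
\|\NN_t(z)-\NN_t(z')\|_{\HH}\le C(\|z\|_{\HH}+\|z'\|_{\HH})\|z-z'\|_{\HH},\qquad\NN_t(0)=0 .
\end{equation}
Write $M=M^1$ and $\NN=\NN_1$. Solutions that stay near $\vec W$ correspond, through $z_n=\vec h(n)$, to small sequences such that
\begin{equation}
\label{rec}
z_{n+1}=Mz_n+\NN(z_n).
\end{equation}

\step{Step 1. Existence.} Let $\gamma=\frac34e_0$. On the unit ball for the norm $\sup_{n\ge n_0}e^{\gamma n}\|z_n\|_{\HH}$, consider the equation
\begin{equation}
\label{fix}
z_n=ae^{-e_0n}Y_--\sum_{k\ge n}M^{n-1-k}\NN(z_k),\qquad n\ge n_0 .
\end{equation}
By \eqref{linear}, \eqref{quad} and $2\gamma>e_0$, the sum is $O(e^{-2\gamma n})$, and the right-hand side has Lipschitz constant $O(e^{-\gamma n_0})$. For every large $n_0$ it is therefore a contraction of the ball. Its fixed point satisfies \eqref{rec} and $z_n=O(e^{-e_0n})$. The sum is then $O(e^{-2e_0n})$. This gives \eqref{Ua} at integer times, and at all large times by \eqref{quad}.

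\step{Step 2. Uniqueness.} Let $(z_n)_{n\ge n_0}$ satisfy \eqref{rec} and $z_n=O(e^{-cn})$, with $c>0$. By \eqref{linear}, $M^{n-m}(1-P)z_m\to0$ as $m\to\infty$. Solving \eqref{rec} backward for $(1-P)z_n$ and forward for $Pz_n$, we get
\begin{align*}
(1-P)z_n&=-\sum_{k\ge n}M^{n-1-k}(1-P)\NN(z_k),\\
e^{e_0n}Pz_n&=e^{e_0n_0}Pz_{n_0}+\sum_{n_0\le k<n}e^{e_0(k+1)}P\NN(z_k).
\end{align*}
Hence $z_n=O(ne^{-\min(2c,e_0)n})$. After finitely many iterations we may take $c>\gamma$. The last series then converges, so $e^{e_0n}Pz_n\to aY_-$ for some $a$, and the two identities combine into \eqref{fix}. For large $n_0$ the sequence lies in the ball of Step 1, so it is the fixed point. Finally, \eqref{Ua} determines $a$.
\end{proof}

\section{Proof of the theorems}
\label{sec.proofs}
We first record a consequence of Sections \ref{sec.sub} and \ref{sec.super}. Let $u$ be a nonstationary threshold solution with $\liminf_{t\to T_+}\dd(t)>0$. By Claim \ref{cl.var}, $\dd$ is bounded below on $[0,T_+)$. Since $\|\nabla u\|_2^2\le A+D$, Propositions \ref{prop.scat} and \ref{prop.blowup} give
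\begin{equation}
\label{away}
\left\{
\begin{aligned}
\|\nabla u_0\|_2<\|\nabla W\|_2&\ \Longrightarrow\ T_+=+\infty\text{ and }\|u\|_{S(0,+\infty)}<\infty,\\
\|\nabla u_0\|_2>\|\nabla W\|_2&\ \Longrightarrow\ T_+<+\infty .
\end{aligned}\right.
\end{equation}
The same is true for negative times.

\begin{proof}[Proof of Theorem \ref{th.exist}]
By the uniqueness in Proposition \ref{prop.fixed}, $U^0=W$, each $U^a$ is radial, and
\begin{equation}
\label{shift}
U^a(t+T)=U^{ae^{-e_0T}}(t).
\end{equation}
We can thus fix $a_0>0$ such that $W^\pm:=U^{\pm a_0}$ are defined on $[0,+\infty)$. They converge to $\vec W$, so they are threshold solutions. By \eqref{Ua},
$$\|\nabla W^\pm(t)\|_2^2=A\pm2a_0e^{-e_0t}\int W^p\YY+O(e^{-2e_0t}).$$
As $\YY>0$, the inequalities on $\|\nabla W^\pm\|_2$ hold for large $t$, and for all $t$ by Claim \ref{cl.var}. By the last assertion of Proposition \ref{prop.conv}, $\liminf_{t\to-T_-}\dd(t)>0$ for both solutions. Their behavior for negative times is then given by \eqref{away}.
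\end{proof}

\begin{proof}[Proof of Theorem \ref{th.classif}]
Case \eqref{c.crit} is contained in Claim \ref{cl.var}. Assume $\|\nabla u_0\|_2\ne\|\nabla W\|_2$. If $\liminf\dd>0$ at both ends of $I$, then \eqref{away} shows that $I=\RR$ and $\|u\|_{S(\RR)}<\infty$ in case \eqref{c.sub}, and that $I$ is bounded in case \eqref{c.super}.

Otherwise, reversing time if necessary, Proposition \ref{prop.conv} applies. Up to symmetries, $\vec u(t)$ converges exponentially to $\vec W$. By Proposition \ref{prop.fixed}, $u=U^a$ with $a\ne0$, and by \eqref{shift} it is a time translate of $W^-$ or $W^+$. Comparing the gradients, it is $W^-$ in case \eqref{c.sub} and $W^+$ in case \eqref{c.super}. In the first case $I=\RR$ by Theorem \ref{th.exist}.
\end{proof}

\appendix
\section{Two computations}
\label{app}
\noindent\emph{Proof of \eqref{g'} and \eqref{y''}.} For a function $\phi$ and a vector field $\psi$, both smooth and compactly supported, \eqref{CP} gives
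\begin{align*}
\frac d{dt}\int\phi\,u\,\partial_tu&=\int\phi\big(|\partial_tu|^2-|\nabla u|^2+|u|^{2^*}\big)+\frac12\int u^2\Delta\phi,\\
\frac d{dt}\int\partial_tu\,\psi\cdot\nabla u&=-\sum_{i,k}\int\partial_i\psi_k\,\partial_iu\,\partial_ku-\int\Div\psi\Big(\frac{|\partial_tu|^2-|\nabla u|^2}2+\frac{|u|^{2^*}}{2^*}\Big).
\end{align*}
Take $\phi=\varphi_\rho$ and $\psi=x\varphi_\rho$. Up to $O(\int_{|x|\ge\rho}r(u))$, the right-hand sides are $\|\partial_tu\|_2^2-K(u)$ and $-\frac N2\|\partial_tu\|_2^2+\frac{N-2}2K(u)$. Up to the same error, $g_\rho'=-\frac12(\|\partial_tu\|_2^2+K(u))$ and $y_\rho''=2(\|\partial_tu\|_2^2-K(u))$. We conclude by \eqref{DK}.

\step{Proof of \eqref{eq.w}.} Let $\alpha=\frac{N-2}2$ and $\Lambda=y\cdot\nabla$. From $v=\tau^{-\alpha}w(s,y)$ we get $\partial_tv=\tau^{-\alpha-1}(\partial_s-\alpha-\Lambda)w$, and then
\begin{align*}
\tau^{\alpha+2}\,\Box v&=(\partial_s-\alpha-1-\Lambda)(\partial_s-\alpha-\Lambda)w-\Delta w\\
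&=\partial_s^2w+B\partial_sw+\Big(-\Delta+\Lambda^2+(N-1)\Lambda+\frac{N(N-2)}4\Big)w .
\end{align*}
Since $\nabla\omega=\omega^3y$, we have
$$\frac1\omega\Div\big(\omega(\nabla w-y\Lambda w)\big)=\Delta w-N\Lambda w-\Lambda^2w+\Lambda w,$$
so the last operator is $\LL$. Finally $\tau^{\alpha+2}f(v)=f(w)$.

\end{document}
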